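\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Z}{\mathbb{Z}}

\title{The conjugacy problem for polynomially growing outer automorphisms of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a polynomially growing automorphism of a free group, we construct a simply connected $2$-complex on which its mapping torus acts cocompactly. The complex is canonical, in that every isomorphism of mapping tori which respects the maps to $\Z$ induces an isomorphism of complexes. We use it to solve the conjugacy problem for polynomially growing elements of $\Out(F_n)$ and of $\Aut(F_n)$. In $\Out(F_n)$ this was previously known for elements of linear growth, for unipotent elements, and for $n\leq 3$.

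More generally, we solve the fibre and orientation preserving mixed Whitehead problem for all mapping tori of polynomially growing automorphisms.
\end{abstract}

\noindent 2020 \textit{Mathematics subject classification.} 20E36, 20F10, 20E08, 20F65.

\noindent \textit{Key words.} Free-by-cyclic groups, conjugacy problem, outer automorphisms, deformation spaces, complexes of groups.

\section{Introduction}

Let $F_n$ be the free group of rank $n$, and let $\Phi\in\Aut(F_n)$ represent $\varphi\in\Out(F_n)$. The \emph{mapping torus} of $\Phi$ is the group
$$G_\Phi=\langle F_n,t \mid txt^{-1}=\Phi(x),\ x\in F_n\rangle.$$
It has a \emph{degree} homomorphism to $\Z$, which kills $F_n$ and sends $t$ to $1$. We call $\Phi$ and $\varphi$ \emph{polynomially growing} if, for each $x\in F_n$, the cyclically reduced length of $\Phi^k(x)$ is bounded by a polynomial in $k$.

Two outer automorphisms are conjugate exactly when there is a degree-preserving isomorphism between their mapping tori. Whether this can be decided algorithmically is a long-standing open question (see for instance \cite{AGHW26}). In this paper we answer it for the whole polynomially growing class.

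\begin{theorem}\label{intro1}(Corollary \ref{conjugacy})
There is an algorithm which, given two polynomially growing elements of $\Out(F_n)$, decides whether they are conjugate in $\Out(F_n)$. The same holds for $\Aut(F_n)$.
\end{theorem}

We obtain this as a special case of a statement in which finitely many tuples of elements are also to be matched. Dahmani and Touikan \cite{DT21} call this the \emph{fibre and orientation preserving mixed Whitehead problem}.

\begin{theorem}\label{intro2}(Theorem \ref{main})
There is an algorithm with the following input and output. The input is a pair of polynomially growing automorphisms $\Phi,\Phi'$, finite tuples $S_1,\dots,S_r$ in $G_\Phi$, and finite tuples $S'_1,\dots,S'_r$ in $G_{\Phi'}$. The output says whether some degree-preserving isomorphism $G_\Phi\to G_{\Phi'}$ takes each $S_j$ to a conjugate of $S'_j$.
\end{theorem}

The conjugating elements can also be required to lie in $F_n$. So there is an analogue of Whitehead's algorithm for the centraliser of any polynomially growing outer automorphism.

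\subsection{Historical Context}

The conjugacy problem in $\Out(F_n)$ has been attacked from two ends.

One end is exponential growth. Irreducible automorphisms were treated by Sela \cite{Sel95} and Los \cite{Los96}, and atoroidal ones by Dahmani \cite{Dah16}. A general solution was outlined in unpublished work of Lustig. The problem is solved for all of $\Out(F_3)$ by Dahmani, Francaviglia, Martino and Touikan \cite{DFMT25}.

The other end is polynomial growth. Krsti\'c dealt with elements of finite order \cite{Krs89}, and Cohen and Lustig with Dehn twists \cite{CL99}. Krsti\'c, Lustig and Vogtmann combined the two cases to cover linear growth \cite{KLV01}. The closest result to ours is the theorem of Feighn and Handel \cite{FH25}, which solves the problem for polynomially growing elements that act unipotently on homology. Every polynomially growing element has a unipotent power. However, elements with conjugate powers need not be conjugate, so their theorem does not imply Theorem \ref{intro1}. Our proof does not use it, and gives a new proof of it.

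The two ends are linked by work of Dahmani and Touikan \cite{DT21}. They reduce the general conjugacy problem to a list of questions about mapping tori of polynomially growing automorphisms, and they answer these questions for unipotent automorphisms of linear growth \cite{DT23}. The problems solved by Theorems \ref{intro1} and \ref{intro2} are on that list. The list has further items, concerning subgroups and finite quotients, which we do not address. In particular we make no claim about exponentially growing automorphisms.

Finally, Andrew, Guerch, Horbez and Wade have recently shown that centralisers in $\Out(F_n)$ are of type VF \cite{AGHW26}.

\subsection{Our methods}

Our approach shares the idea of a canonical deformation space with the strategy that Jones uses for large-type Artin groups \cite{Jon24}. There, one first finds a family of subgroups, the chunks, that every isomorphism must permute. No single splitting over the chunks is preferred, but the deformation space of all of them is canonical. One then shows that only finitely many pieces of combinatorial data remain, and describes the automorphisms that preserve the data by vertex automorphisms and twists, as in \cite{Lev05}.

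For a mapping torus, the part of the chunks is played by the maximal subgroups of the fibre on which the growth is slower than the maximum. They determine a canonical deformation space, from which we extract a canonical tree using the cylinders of Guirardel and Levitt \cite{GL11}. These splittings are not new. They go back to Macura \cite{Mac02} and Cohen and Lustig \cite{CL99}, and they appear in \cite{AM22,DT23,KV24}.

The difficulty is that our chunks are far from rigid. They split again, and an edge group at one level is usually hyperbolic in the tree at the next level, so the trees cannot be combined into a single tree. We combine them into a $2$-complex instead, by coning off the axes of these edge groups.

\begin{theorem}\label{intro3}(Theorem \ref{canonical})
Let $\Phi$ be polynomially growing. Then $G_\Phi$ acts cocompactly on a canonical, computable, simply connected complex of dimension at most $2$. Triangle stabilisers are trivial and edge stabilisers are virtually abelian. Each vertex stabiliser is either virtually abelian or the mapping torus of a finite order outer automorphism of a free group.
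\end{theorem}

Since the complex is canonical, an isomorphism of mapping tori amounts to an isomorphism of finite complexes of groups. At a large vertex, this is a Whitehead problem in a virtually free group, which Dahmani and Guirardel have solved \cite{DG11}. Different vertices interact only through virtually abelian groups, so what is left is a problem in linear arithmetic. For graphs of groups, this way of finishing is due to Dahmani and Groves \cite{DGr08}.

Being canonical also removes the need for unipotence. We build each tree for a unipotent power, and the full mapping torus then acts on it automatically.

\section{Preliminaries}

Section \ref{secFibred} concerns mapping tori and Section \ref{secCT} train tracks. Section \ref{secWh} concerns the Whitehead problem and Section \ref{secCG} complexes of groups. We write $\ad_g$ for the map $x\mapsto gxg^{-1}$.

\subsection{Fibred groups}\label{secFibred}

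\begin{definition}
A \emph{fibred group} is a group $G$ with a non-zero homomorphism $\deg:G\to\Z$ whose kernel $F$, the \emph{fibre}, is free of finite rank. Let $t$ be an element of least positive degree. The \emph{monodromy} is the class of $\ad_t$ in $\Out(F)$. We call $G$ \emph{polynomial} if the monodromy is polynomially growing, and \emph{periodic} if it has finite order. Isomorphisms of fibred groups are required to preserve degree.
\end{definition}

A fibred group is torsion-free. We present it to an algorithm by a basis of $F$, the automorphism $\ad_t$, and the integer $\deg t$.

Let $R\leq G$ be a subgroup on which $\deg$ is non-zero, with $R\cap F$ finitely generated. Then $R$ is fibred. It is polynomial if $G$ is, because finitely generated subgroups of $F$ are quasiconvex. Given a basis of $R\cap F$ and an element of $R$ of least positive degree, membership in $R$ is decidable.

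The next theorem combines the solutions to the conjugacy problem in $G$ and to the twisted conjugacy problem in $F$.

\begin{theorem}\label{bmmv}\cite{BMMV06,BM16}
Given two elements of a fibred group, one can decide whether they are conjugate, and whether they are conjugate by an element of the fibre.
\end{theorem}

We call a group \emph{small} if it is trivial, $\Z$, $\Z^2$, or the Klein bottle group. A fibred group with abelian fibre is small and periodic. A \emph{Seifert group} is a periodic fibred group with non-abelian fibre. A \emph{flat} subgroup of a Seifert group is the normaliser of a maximal cyclic subgroup of the fibre.

\begin{lemma}\label{seifert}
Let $Z$ be a Seifert group with fibre $F$.
\begin{enumerate}
\item The centre of $Z$ is generated by an element $z$ of some degree $D>0$, and $\bar Z=Z/\langle z\rangle$ is virtually free. The degree descends to a map $\deg:\bar Z\to\Z/D$, and $x\mapsto(\bar x,\deg x)$ identifies $Z$ with
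$$\{(\bar x,m)\in \bar Z\times\Z : m\equiv\deg \bar x \bmod D\}.$$
\item Flat subgroups are small and contain $z$. A non-trivial small subgroup either lies in a unique flat subgroup, or is cyclic and \emph{virtually central}, meaning that it meets $\langle z\rangle$ in a subgroup of finite index.
\item One can compute $z$, decide whether a small subgroup is virtually central, compute the flat subgroup containing it if not, and decide conjugacy of flat subgroups.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $m$ be the order of the monodromy. Some $z\in Ft^m$ centralises $F$. The commutator $[t,z]$ lies in $F$ and centralises $F$, so $z$ is central. Since $F$ has trivial centre, $z$ generates the centre of $Z$. The subgroup $F\times\langle z\rangle$ has finite index, and (1) follows.

A flat subgroup is fibred with cyclic fibre, so it is small. Let $A$ be any non-trivial small subgroup, and project $A\cap(F\times\langle z\rangle)$ to $F$. The image is a cyclic group normalised by $A$. If it is trivial then $A$ is virtually central, and $\deg$ embeds $A$ in $\Z$. Otherwise it lies in a unique maximal cyclic subgroup of $F$, and this is the only such subgroup that $A$ normalises. This proves (2).

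For (3), we find $z$ by a search. The group $Z$ acts on conjugacy classes of $F$ through the $m$ powers of the monodromy, so the remaining tasks reduce to root extraction and the conjugacy problem in $F$.
\end{proof}

\subsection{Train tracks}\label{secCT}

For a self-map $f$ of a graph, $f_\#(\sigma)$ denotes the path or circuit $f(\sigma)$ pulled tight. A path is \emph{Nielsen} if $f_\#(\sigma)=\sigma$. We use the completely split train track maps of Feighn and Handel, and record only the properties that we need.

\begin{theorem}\label{ct}\cite[Section 4]{FH11}, \cite{FH18}
There is a computable function $N(n)\geq1$ and an algorithm with the following output. Given a polynomially growing $\varphi\in\Out(F_n)$ with $n\geq 2$, it produces a homotopy equivalence $f:\Gamma\to\Gamma$ representing $\varphi^{N(n)}$, where $\Gamma$ is a finite graph without valence one vertices, such that the following hold.
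\begin{enumerate}
\item Every vertex is fixed. The edges can be oriented and ordered so that $f(E)=Eu_E$, where $u_E$ is a closed path in earlier edges. We call $E$ \emph{fixed} if $u_E$ is trivial, \emph{linear} if $u_E$ is a non-trivial Nielsen path, and of \emph{higher order} otherwise.
\item If $\sigma$ joins two vertices and $f^m_\#(\sigma)=\sigma$ for some $m\geq1$, then $\sigma$ is Nielsen. It is then a concatenation of fixed edges and paths $Ew\bar E$, with $E$ linear and $w$ a closed Nielsen path in earlier edges.
\item There is no cancellation between $E$ and $u_E$ under iteration. Each $u_E$, and some iterate of each circuit, is a concatenation of terms between which there is no cancellation under iteration. Each term is an edge, a Nielsen path, or an exceptional path. Exceptional paths grow linearly and cross no edge of higher order.
\end{enumerate}
\end{theorem}

By (2) and induction, Nielsen paths cross no edge of higher order. Put $d(E)=0$ for fixed edges and $d(E)=1$ for linear edges. For an edge of higher order, put
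$$d(E)=1+\max\{d(E') : u_E \text{ crosses } E'\}\geq 2.$$
By (3), the length of $f^k_\#(E)$ is $1+\sum_{j<k}|f^j_\#(u_E)|$. It follows by induction that this length grows like $k^{d(E)}$.

\subsection{The Whitehead problem}\label{secWh}

\begin{theorem}\label{dg}\cite[Theorem 8.1]{DG11}
Given hyperbolic groups $V,V'$, each with a finite list of finite tuples, one can decide whether some isomorphism $V\to V'$ takes each tuple to a conjugate of the corresponding tuple. One can also compute a finite generating set for the group of automorphisms of $V'$ that take each of its tuples to a conjugate of itself.
\end{theorem}

We need a version with several basepoints. Let $V,V'$ be virtually free, let $\pi:V\to\Z/D$ and $\pi':V'\to\Z/D$ be homomorphisms, and let $I$ be a finite set. A \emph{Whitehead system} is a finite set of equations
$$\alpha(g)=\gamma_i\,g'\,\gamma_j^{-1},$$
with constants $g\in V$, $g'\in V'$ and indices $i,j\in I$, possibly equal. The unknowns are elements $\gamma_i\in V'$ and an isomorphism $\alpha:V\to V'$ with $\pi'\alpha=\pi$.

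Let $\mathcal A$ be the set of pairs $(\beta,\delta)\in\Aut(V')\times V'^I$ such that $\pi'\beta=\pi'$ and $\beta(g')=\delta_ig'\delta_j^{-1}$ for each equation of the system. The rule
\begin{equation}\label{law}
(\beta,\delta)\cdot(\alpha,\gamma)=\big(\beta\alpha,\ (\beta(\gamma_i)\delta_i)_{i\in I}\big)
\end{equation}
makes $\mathcal A$ a group. The same rule defines an action of $\mathcal A$ on the set of solutions. This action is transitive: to take $(\alpha,\gamma)$ to $(\tilde\alpha,\tilde\gamma)$, use $\beta=\tilde\alpha\alpha^{-1}$ and $\delta_i=\beta(\gamma_i)^{-1}\tilde\gamma_i$.

\begin{lemma}\label{whitehead}
Given a Whitehead system, one can decide whether it has a solution, find one if so, and compute a finite generating set of $\mathcal A$.
\end{lemma}
\begin{proof}
First ignore $\pi$ and $\pi'$. Form the graph with vertex set $I$ and one edge for each equation, and choose a maximal tree and a root in each component. The equations in the tree with root $r$ say precisely that $\gamma_i=\alpha(p_i)^{-1}\gamma_rp'_i$, for computable $p_i\in V$ and $p_i'\in V'$. Each remaining equation in that component becomes
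$$\alpha(p_igp_j^{-1})=\gamma_r\,(p'_ig'p_j'^{-1})\,\gamma_r^{-1}.$$
So the system says that one tuple per component is sent to a conjugate of a given tuple, and Theorem \ref{dg} decides solvability. A solution is then found by a search.

Likewise, $\mathcal A$ is an extension of the automorphism group in Theorem \ref{dg} by the product of the centralisers of the tuples. Centralisers of finite sets in a hyperbolic group have computable finite generating sets \cite{GS91}. So we can compute generators of $\mathcal A$.

To restore the conditions on $\pi$ and $\pi'$, let these generators act on the finite set $\mathrm{Hom}(V',\Z/D)$. We check whether $\pi\alpha^{-1}$ lies in the orbit of $\pi'$, and we compute the stabiliser of $\pi'$ by Schreier's method.
\end{proof}

\subsection{Complexes of groups}\label{secCG}

We follow \cite[Chapter III.$\mathcal C$]{BH99}. Let a fibred group $G$ act cocompactly on a simply connected simplicial complex $K$, in such a way that the stabiliser of each simplex fixes it pointwise. Choose a set $\Sigma$ of orbit representatives of simplices.

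An \emph{arrow} $a$ is a pair consisting of a simplex $i(a)\in\Sigma$ and a proper face of it. Choose $h_a\in G$ taking this face to its representative $t(a)\in\Sigma$, and put $\psi_a=\ad_{h_a}:G_{i(a)}\to G_{t(a)}$. If $t(b)=i(a)$, there is a composite arrow $ab$ from $i(b)$ to $t(a)$, and we put $g_{a,b}=h_ah_bh_{ab}^{-1}\in G_{t(a)}$.

Let $G'$ act on $K'$ in the same way. A \emph{matching} is a pair of bijections $\sigma\mapsto\sigma'$ and $a\mapsto a'$, on representatives and on arrows, which respects $i$, $t$ and composition. There are finitely many matchings. For each one, consider the following unknowns:
\begin{itemize}
\item degree-preserving isomorphisms $\alpha_\sigma:G_\sigma\to G'_{\sigma'}$,
\item elements $\gamma_a\in G'_{t(a')}$,
\item integers $n_\sigma$.
\end{itemize}
We impose these equations on them:
\begin{align}
\alpha_{t(a)}\circ\psi_a&=\ad_{\gamma_a}\circ\psi_{a'}\circ\alpha_{i(a)},\label{e1}\\
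\alpha_{t(a)}(g_{a,b})\,\gamma_{ab}&=\gamma_a\,\psi_{a'}(\gamma_b)\,g_{a',b'},\label{e2}\\
\deg\gamma_a&=n_{t(a)}-n_{i(a)}+\deg h_a-\deg h_{a'}.\label{e3}
\end{align}

An \emph{isomorphism of actions} $(\alpha,\beta)$ is an isomorphism of fibred groups $\alpha:G\to G'$ together with an $\alpha$-equivariant isomorphism $\beta:K\to K'$. It induces a matching. Given elements $k_\sigma\in G'$ with $k_\sigma\beta(\sigma)=\sigma'$, put
\begin{equation}\label{e4}
\alpha_\sigma=\ad_{k_\sigma}\circ\alpha,\qquad \gamma_a=k_{t(a)}\,\alpha(h_a)\,k_{i(a)}^{-1}\,h_{a'}^{-1}.
\end{equation}

\begin{lemma}\label{develop}
The values \eqref{e4}, together with $n_\sigma=\deg k_\sigma$, solve \eqref{e1}--\eqref{e3}. Conversely, in any solution the $\alpha_\sigma$ and $\gamma_a$ are given by \eqref{e4}, for some isomorphism of actions and some $k_\sigma$ such that $n_\sigma-\deg k_\sigma$ is independent of $\sigma$.
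\end{lemma}
\begin{proof}
The first claim follows by substitution.

Equations \eqref{e1} and \eqref{e2} define an isomorphism of the quotient complexes of groups. Since $K$ and $K'$ are simply connected, the two actions are the actions of the fundamental groups on the universal developments \cite[III.$\mathcal C$.3.15]{BH99}. So a solution is induced, through \eqref{e4}, by a group isomorphism $\alpha$ and an equivariant isomorphism $\beta$ \cite[III.$\mathcal C$.2.18 and Section 3]{BH99}.

It remains to check degrees. The homomorphism $\eta=\deg\circ\,\alpha-\deg$ vanishes on all stabilisers. Put $m_\sigma=n_\sigma-\deg k_\sigma$. Comparing \eqref{e3} with \eqref{e4} gives $\eta(h_a)=m_{t(a)}-m_{i(a)}$. So the function $g\sigma\mapsto m_\sigma+\eta(g)$ is well defined on simplices, and it takes the same value on a simplex and on its faces. As $K$ is connected, this function is constant. Hence $\eta=0$ and $m_\sigma$ is independent of $\sigma$.
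\end{proof}

\section{Canonical complexes for mapping tori}

We call a construction of a $G$-complex \emph{canonical} if every isomorphism of the input data induces an equivariant isomorphism of complexes, compatibly with composition, and $\ad_g$ induces the action of $g$. This is automatic when the simplices are defined in terms of the input data alone.

We call the complex \emph{computable} if we can list orbit representatives of simplices, with generators of their stabilisers and with their faces written as translates of representatives. All our stabilisers are fibred subgroups or cyclic, so equality of two translates is decidable.

\subsection{Trees}

Let $G$ be a polynomial fibred group which is not periodic, with fibre $F$ of rank $n$ and monodromy $\varphi$. Put $N=N(n)$, $\psi=\varphi^N$ and $H=\langle F,t^N\rangle$. We call the elements of the coset $Ft^N$ \emph{lifts}. Both $H$ and the set of lifts are preserved by isomorphisms of fibred groups.

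\begin{proposition}\label{tree}
There is a canonical, computable, cocompact $G$-tree $T$, without inversions, with the following properties.
\begin{enumerate}
\item Each vertex stabiliser is a polynomial fibred group. It is periodic, or its fibre has rank less than $n$.
\item Either all edge stabilisers are infinite cyclic, or all vertex stabilisers are periodic and all edge stabilisers are small and non-trivial.
\item Segments of length $5$ have trivial stabiliser.
\item If $g\neq1$ is elliptic, then $\Fix(g^N)$ is bounded. Its centre is a vertex $c(g)$, which can be computed from $g$.
\end{enumerate}
\end{proposition}

Note that $g$ fixes $c(g)$, and that $c(g)=c(g^{-1})$.

\begin{proof}
Take $f:\Gamma\to\Gamma$ from Theorem \ref{ct}, and let $d$ be the largest value of $d(E)$. In each of two cases we construct an $H$-tree and then describe it in terms of $H$ and the lifts alone. The description will show that the tree is canonical, and hence that $G$ acts on it by conjugation. As $G$ is torsion-free and $H$ has finite index, it is enough to prove (3) for $H$.

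\medskip
\noindent\emph{Case 1: $d\geq2$.} Call $E$ a \emph{top} edge if $d(E)=d$. Let $\Gamma'$ consist of all the vertices and all the other edges. Every $u_E$ lies in $\Gamma'$, and $f$ restricts to a homotopy equivalence of each component of $\Gamma'$.

In the universal cover of $\Gamma$, collapse each component of the preimage of $\Gamma'$ to a point. This gives a minimal $F$-tree $S$ with trivial edge stabilisers. The elements of $Ft^N$ correspond to the lifts of $f$ to the universal cover, and these induce automorphisms of $S$. So $H$ acts on $S$.

In particular, the number of top edges in a circuit is preserved by $f_\#$. By Theorem \ref{ct}(3), a circuit that crosses a top edge has an iterate in which that edge is a term, so it grows like $k^d$. A circuit in $\Gamma'$ grows with degree less than $d$. Hence $d$ is determined by $\psi$, and the elements of $F$ that are elliptic in $S$ are those whose conjugacy classes grow with degree less than $d$.

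Let $\mathcal V$ be the set of non-trivial vertex stabilisers of $F$ on $S$. These are the maximal non-trivial subgroups of $F$ that consist of such elements, so $\mathcal V$ is canonical. We identify each member of $\mathcal V$ with the unique vertex that it fixes.

An edge $\varepsilon$ of $S$ comes from an edge of the universal cover. Its stabiliser in $H$ is generated by the lift $\tau_\varepsilon$ that fixes the initial point of that edge. Suppose that $\tau_\varepsilon^m=\tau_{\varepsilon'}^m$ for some $m\geq 1$. Then the path between the two initial points projects to a path fixed by $f^m_\#$. By Theorem \ref{ct}(2) this is a Nielsen path, so it crosses no top edge. Thus $\tau_\varepsilon=\tau_{\varepsilon'}$, and $\varepsilon,\varepsilon'$ have the same initial vertex in $S$. So for each $\tau=\tau_\varepsilon$, the edges fixed by a non-trivial power of $\tau$ form a star $Y_\tau$, directed away from a vertex $v_\tau$.

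The terminal vertex of every edge of $S$ lies in $\mathcal V$, because $u_E$ is a non-trivial closed path. A vertex not in $\mathcal V$ comes from a contractible component of $\Gamma'$, which $f$ fixes pointwise. Such a vertex is the centre of a single star, and it has valence at least two. So each $Y_\tau$ contains at least two members of $\mathcal V$. It follows that the set $\mathcal T=\{\tau_\varepsilon\}$ consists exactly of the lifts that normalise at least two members of $\mathcal V$.

Join $\tau\in\mathcal T$ to $V\in\mathcal V$ when $\tau$ normalises $V$. The resulting graph is canonical. It is a tree, since it is obtained from $S$ by replacing each star $Y_\tau$ with the cone on $Y_\tau\cap\mathcal V$.

The centraliser $C_F(\tau)$ fixes $v_\tau$ and acts freely on the edges of $Y_\tau$. So the edge $(\tau,V)$ has non-trivial stabiliser in $F$ exactly when $V=v_\tau$ and $C_F(\tau)\neq1$. Collapse all such edges, and call the result $T$.

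The group $F$ acts freely on the edges of $T$, so edge stabilisers in $G$ are infinite cyclic. Vertex stabilisers in $F$ are trivial or belong to $\mathcal V$, so they are proper free factors. The orientation of the edges from $\mathcal T$ to $\mathcal V$ is invariant. A non-trivial element of $H$ that fixes an edge is a power of some $\tau\in\mathcal T$. Its fixed set is a star with at least two edges, centred at the image of $\tau$. This proves (1)--(3), and the first part of (4).

We turn to computability. The tree $T$ is obtained from $S$ as follows. For each $\tau$ with $C_F(\tau)=1$ and $v_\tau\in\mathcal V$, insert a new edge at $v_\tau$ and move the edges of $Y_\tau$ to its other end. For $\tau=\tau_\varepsilon$, consider the component of the fixed subgraph of $\Gamma$ that contains the initial point of the corresponding top edge. By Theorem \ref{ct}(2), we have $C_F(\tau)=1$ exactly when this component is a tree at which no linear edge begins. In that case the edges of $Y_\tau$ are the top edges that begin on one lift of this tree. So $T$ is computable as an $H$-tree.

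To compute $c(g)$, find a vertex $v$ fixed by $g^N$. Then $g^N$ fixes an edge exactly when it is conjugate in $H_v$ to a power of one of finitely many edge generators. The exponent is determined by the degree, so Theorem \ref{bmmv} decides this. If there is such an edge, then $c(g)$ is its initial vertex. Otherwise $c(g)=v$.

\medskip
\noindent\emph{Case 2: $d\leq1$.} Here all conjugacy classes grow at most linearly, so this case is distinguished from Case 1 by $\psi$. We claim that $H$ acts cocompactly on a bipartite tree $T$, with black and white vertices, such that:
\begin{itemize}
\item[(a)] A black vertex $v$ has stabiliser $F_v\times\langle t_v\rangle$, where $F_v\leq F$ is finitely generated and non-abelian, and $t_v$ is a lift.
\item[(b)] The edges at a black vertex $v$ have pairwise distinct stabilisers, of the form $\langle w\rangle\times\langle t_v\rangle$ with $\langle w\rangle$ maximal cyclic in $F_v$. Each edge has the same stabiliser as its white endpoint.
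\item[(c)] A white vertex has finitely many neighbours $v$, and at least two. Their elements $t_v$ are pairwise distinct.
\end{itemize}

Indeed, replacing each linear edge $E$ by an annulus from $Eu_E\bar E$ to $u_E$ exhibits $\psi$ as a Dehn twist. By \cite[Sections 6--8]{CL99} it has an efficient representative, which has at least one edge since $\psi\neq 1$. In the associated $F$-tree, vertex stabilisers $F_v$ are non-abelian and edge stabilisers are maximal cyclic. Each $v$ has a lift $t_v$ that centralises $F_v$. The edges with a given stabiliser $\langle w\rangle$ form a finite segment, along which consecutive lifts $t_v$ differ by non-zero powers of $w$, all of the same sign. Replacing each such segment by the cone on its vertices, with a white apex, gives $T$. Compare \cite{AM22,DT23}.

Conditions (a)--(c) can be checked in the quotient graph of groups. So we can find such a tree by enumerating presentations of $H$.

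An element that fixes two edges at a black vertex $v$ lies in $\langle t_v\rangle$. By (c), we have $\langle t_v\rangle\cap\langle t_{v'}\rangle=1$ when $v,v'$ are at distance two. This gives (3). It also shows that the fixed set of a non-trivial elliptic $h\in H$ is one of the following:
\begin{itemize}
\item the ball of radius two about a black vertex $v$, if $h\in\langle t_v\rangle$;
\item the star of a white vertex;
\item a single black vertex.
\end{itemize}
We can tell which case occurs, and find the centre, by solving conjugacy problems in the groups $F_v$ and inspecting the finitely many neighbours of a white vertex. This gives (4).

By (3), the centraliser of a hyperbolic element is cyclic. So a lift $\tau$ with $C_F(\tau)$ non-abelian is elliptic, and $C_F(\tau)$ fixes the centre $v$ of $\Fix(\tau)$. Then $v$ is black, $\tau=t_v$ and $C_F(\tau)=F_v$. Thus the black vertices correspond to the non-abelian subgroups $C_F(\tau)$, where $\tau$ is a lift. A non-trivial element of $F$ fixes a single vertex or the star of a white vertex, if it is elliptic. So the white vertices correspond to the non-trivial intersections of two such subgroups, and adjacency is inclusion. Hence $T$ is canonical. Stabilisers in $G$ contain those in $H$ with finite index, which gives (1) and (2).

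\medskip
In both cases the vertices of $T$ are labelled by finitely generated subgroups of $F$ or by lifts, and $t$ acts on the labels by conjugation. Equality of labels is decidable, so we can find the action of $t$ on a fundamental domain by a search. Thus $T$ is computable as a $G$-tree.
\end{proof}

\begin{lemma}\label{axes}
Let $g\in G$ be hyperbolic in $T$, with axis $\ell$. The stabiliser $G_\ell$ is infinite cyclic and acts freely on $\ell$. It equals $C_G(g)$, and it can be computed. Two distinct axes have bounded intersection. One can decide whether two hyperbolic elements have the same axis, and whether their axes lie in the same orbit.
\end{lemma}
\begin{proof}
By Proposition \ref{tree}(3), $G_\ell$ acts faithfully on $\ell$. It is torsion-free, so it is a cyclic group of translations, and hence equals $C_G(g)$.

If $\deg g=0$, then $G_\ell$ is generated by the maximal root of $g$ in $F$. Otherwise it is generated by its element of least positive degree. Some element of $Ft^i$ commutes with $g$ exactly when $t^igt^{-i}$ is conjugate to $g$ by an element of $F$. So we can find the generator by Theorem \ref{bmmv}.

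Let $g$ and $h$ have translation lengths $p$ and $q$. If their axes share a ray, then $g^qh^{\mp p}$ fixes a segment of length $5$. So $g^q=h^{\pm p}$, and the axes are equal. It follows that the axes are equal exactly when $g^q=h^{\pm p}$, and that they lie in the same orbit exactly when $g^q$ is conjugate to $h^{\pm p}$.
\end{proof}

\subsection{Complexes}

To apply induction to a vertex group of $T$, we must remember the edges that were attached to it. We do this with the following notion.

\begin{definition}
A \emph{set of ports} for a polynomial fibred group $G$ is a $G$-set $P$, possibly empty, with finitely many orbits and infinite cyclic stabilisers. If $G$ is periodic, we allow any non-trivial small stabilisers.
\end{definition}

\begin{definition}\label{tame}
A simplicial $G$-complex is \emph{tame} if it is simply connected, cocompact and of dimension at most $2$, and the following hold.
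\begin{enumerate}
\item The stabiliser of each simplex fixes it pointwise.
\item Triangles have trivial stabilisers, and edges have small stabilisers.
\item Each vertex stabiliser is small or a Seifert group. In the second case we speak of a \emph{Seifert vertex}.
\item At a Seifert vertex, each edge stabiliser is trivial, virtually central, or flat.
\end{enumerate}
\end{definition}

\begin{theorem}\label{canonical}
Let $G$ be a polynomial fibred group and $P$ a set of ports. There is a tame $G$-complex $K(G,P)$ whose vertex set contains $P$. For each $x,y\in P$, there is a finite connected subgraph $[x,y]$ of $K(G,P)$ which meets $P$ exactly in $\{x,y\}$. The complex and these subgraphs are canonical in $(G,P)$, and they are computable.
\end{theorem}
\begin{proof}
Suppose first that $G$ is periodic. Begin with a vertex $o$ fixed by $G$. If $G$ is small, join every port to $o$. If $G$ is a Seifert group, join to $o$ every port with virtually central stabiliser. For any other port $x$, let $M$ be the flat subgroup containing $G_x$. Take a vertex labelled $M$, one for each flat subgroup that occurs, and join it to $x$ and to $o$. In both cases we get a tree, and we let $[x,y]$ be the geodesic. All the claims follow from Lemma \ref{seifert}.

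Now suppose that $G$ is not periodic, and argue by induction on the rank of the fibre. Let $T$ be the tree of Proposition \ref{tree}. For a port $x$ with $G_x=\langle g\rangle$, define a subtree $A_x\subseteq T$ as follows. If $g$ is elliptic, then $A_x=\{c(g)\}$ and we call $x$ \emph{elliptic}. Otherwise $A_x$ is the axis of $g$ and we call $x$ \emph{hyperbolic}.

\medskip
\noindent\emph{Assembling the vertex complexes.} For a vertex $v$ of $T$, let $P_v$ consist of the edges of $T$ at $v$, together with the ports $x\in P$ with $A_x=\{v\}$. By Proposition \ref{tree}(2), this is a set of ports for $G_v$. By Proposition \ref{tree}(1), we already have the complex $K_v=K(G_v,P_v)$ and its subgraphs $[p,q]_v$.

Each edge of $T$ is a vertex of exactly two of the complexes $K_v$. Let $K_1$ be obtained from their disjoint union by identifying these pairs of vertices. This is a tree of simply connected complexes glued at points, so it is simply connected. Since the $K_v$ are canonical, $G$ acts on $K_1$. A simplex of $K_v$ has the same stabiliser in $G$ as in $G_v$, so $K_1$ is tame.

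\medskip
\noindent\emph{Coning off the axes.} Let $\ell$ be the axis of a hyperbolic port. For each vertex $v\in\ell$, let $\varepsilon_v^-$ and $\varepsilon_v^+$ be the two edges of $\ell$ at $v$. Put
$$L_\ell=\bigcup_{v\in\ell}\,[\varepsilon_v^-,\varepsilon_v^+]_v\subseteq K_1.$$
This is a connected graph, on which $G_\ell$ acts cocompactly. For each such axis $\ell$, attach the cone on $L_\ell$, with a new apex $a_\ell$. Finally, join each hyperbolic port $x$ to $a_{A_x}$ by an edge. The result is $K(G,P)$.

Coning off connected subcomplexes preserves simple connectivity, by van Kampen's theorem. The new vertices, and the edges from $x$ to $a_{A_x}$, have infinite cyclic stabilisers. The stabiliser of any other new simplex lies in some $G_\ell$ and also stabilises a simplex of $K_1$. It is therefore elliptic in $T$, and so it is trivial by Lemma \ref{axes}. Thus $K(G,P)$ is tame.

\medskip
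\noindent\emph{The subgraphs.} Let $x,y\in P$. If $A_x$ and $A_y$ are the same axis $\ell$, let $[x,y]$ be the union of the edges joining $x$ and $y$ to $a_\ell$.

Otherwise, let $B=A_x\cap A_y$ if this is non-empty, and let $B$ be the shortest segment from $A_x$ to $A_y$ if it is empty. By Lemma \ref{axes}, $B$ is a finite segment. For each vertex $v\in B$, let $Q_v\subseteq P_v$ consist of the edges at $v$ that lie in $A_x\cup B\cup A_y$, together with those of $x,y$ that belong to $P_v$. Define $[x,y]$ to be the union of the following:
\begin{itemize}
\item the graphs $[p,q]_v$, for $v\in B$ and $p,q\in Q_v$;
\item if $x$ is hyperbolic, the edges joining $a_{A_x}$ to $x$ and to each edge of $A_x$ that belongs to some $Q_v$;
\item the corresponding edges for $y$, if $y$ is hyperbolic.
\end{itemize}
This graph is finite. It is connected, because the sets $Q_v$ for consecutive vertices of $B$ share an edge of $B$. By induction it meets $P$ exactly in $\{x,y\}$.

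\medskip
No choices were made, so the construction is canonical. For computability, Proposition \ref{tree} gives the subtrees $A_x$ and the sets $P_v$. Lemma \ref{axes} gives the orbits of the apices $a_\ell$ and their stabilisers. The orbits of simplices in the cone on $L_\ell$ are read from one period of $\ell$ under $G_\ell$. The segment $B$ is found by following geodesics in $T$.
\end{proof}

\begin{example}
Let $\Phi$ send $a\mapsto a$, $b\mapsto ba$ and $c\mapsto cb$. The tree $T$ for $G_\Phi$ is that of the HNN extension of $R=\langle a,b,t\rangle$ with relation $c^{-1}tc=bt$. So $R$ receives two orbits of ports, with stabilisers $\langle t\rangle$ and $\langle bt\rangle$.

The tree for $R$ has one orbit of black vertices, with stabiliser $\langle a,bab^{-1}\rangle\times\langle t\rangle$. The first port is elliptic, and is joined to the corresponding Seifert vertex. The second is hyperbolic, and the triangles in the cone on its axis record how $bt$ passes through the Seifert vertices.
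\end{example}

\section{The conjugacy problem for polynomially growing automorphisms}

We now prove the main theorem. The proof rests on Proposition \ref{presburger}, which turns equations \eqref{e1}--\eqref{e3} for tame complexes into a formula of Presburger arithmetic. That proposition is proved in the two subsections that follow.

\begin{theorem}\label{main}
There is an algorithm for the following problem. The input consists of polynomial fibred groups $G,G'$, finite tuples $S_1,\dots,S_r$ in $G$, finite tuples $S'_1,\dots,S'_r$ in $G'$, and a subset $J\subseteq\{1,\dots,r\}$. The question is whether there are an isomorphism of fibred groups $\alpha:G\to G'$ and elements $h_j\in G'$ such that
$$\alpha(S_j)=h_jS'_jh_j^{-1}\ \text{ for all } j,\qquad \deg h_j=0\ \text{ for } j\in J.$$
\end{theorem}
\begin{proof}
We may assume that corresponding tuples have the same length and have their trivial entries in the same positions, as otherwise the answer is no. Delete the trivial entries, and then any empty tuples. Write $S_j=(s_{j1},s_{j2},\dots)$.

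Let $P$ be the disjoint union of the $G$-sets $G/\langle s_{ji}\rangle$, and let $x_{ji}$ be the base point of $G/\langle s_{ji}\rangle$. For each $j$ and each $g\in G$, attach to $K(G,P)$ a cone with a new apex $gb_j$ on the finite connected graph $g\bigcup_{i,i'}[x_{ji},x_{ji'}]$. The group $G$ acts freely on the new simplices, so the resulting complex $K$ is tame and computable. By Theorem \ref{canonical}, $x_{ji}$ is the only neighbour of $b_j$ in the orbit $Gx_{ji}$. Construct $K'$ from $G'$ in the same way, and include the $x_{ji}$, $b_j$, $x'_{ji}$ and $b'_j$ among the orbit representatives.

We claim that the answer is yes exactly when some matching with $x_{ji}\mapsto x'_{ji}$ and $b_j\mapsto b'_j$ admits a solution of \eqref{e1}--\eqref{e3} in which
\begin{equation}\label{extra}
\alpha_{x_{ji}}(s_{ji})=s'_{ji}\ \text{ for all } j,i,\qquad n_{b_j}=0\ \text{ for } j\in J.
\end{equation}

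Suppose that $\alpha$ and the $h_j$ exist. Then $gx_{ji}\mapsto\alpha(g)h_jx'_{ji}$ is an equivariant bijection between the sets of ports. Since the complexes are canonical, it extends to an isomorphism $K(G,P)\to K(G',P')$. It extends further to $K$ by $gb_j\mapsto\alpha(g)h_jb'_j$. Taking $k_{x_{ji}}=k_{b_j}=h_j^{-1}$ in Lemma \ref{develop} gives a solution satisfying \eqref{extra}.

Conversely, Lemma \ref{develop} turns such a solution into an isomorphism of actions $(\alpha,\beta)$ and elements $k_\sigma$. Put $h_j=k_{b_j}^{-1}$, so that $\beta(b_j)=h_jb'_j$. Looking at neighbours, we find that $\beta(x_{ji})=h_jx'_{ji}$. Hence $k_{x_{ji}}h_j\in\langle s'_{ji}\rangle$, and \eqref{extra} gives $\alpha(s_{ji})=h_js'_{ji}h_j^{-1}$. Since $n_\sigma-\deg k_\sigma$ is constant, the $h_j$ with $j\in J$ all have the same degree. After composing $\alpha$ with an inner automorphism, this degree is zero. This proves the claim.

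There are finitely many matchings. For each of them, Proposition \ref{presburger} decides whether there is a solution satisfying \eqref{extra}.
\end{proof}

\begin{corollary}\label{conjugacy}
Let $\Phi,\Phi'\in\Aut(F_n)$ be polynomially growing, with outer classes $\varphi,\varphi'$. One can decide:
\begin{enumerate}
\item whether $\varphi$ and $\varphi'$ are conjugate in $\Out(F_n)$;
\item whether $\Phi$ and $\Phi'$ are conjugate in $\Aut(F_n)$;
\item given conjugacy classes $[u_1],\dots,[u_r]$ and $[u'_1],\dots,[u'_r]$ in $F_n$, whether some $\theta\in\Out(F_n)$ satisfies $\theta\varphi\theta^{-1}=\varphi'$ and $\theta[u_j]=[u'_j]$ for all $j$.
\end{enumerate}
\end{corollary}
\begin{proof}
The degree-preserving isomorphisms $G_\Phi\to G_{\Phi'}$ are the maps that restrict to some $\Theta\in\Aut(F_n)$ and send $t$ to $ut'$, where $u\in F_n$ and $\Theta\Phi\Theta^{-1}=\ad_u\Phi'$.

So (1) is Theorem \ref{main} with $r=0$. For (3), take $S_j=(u_j)$, $S'_j=(u'_j)$ and $J=\{1,\dots,r\}$. For (2), take $S_1=(t)$, $S'_1=(t')$ and $J=\emptyset$. If $t$ is sent to a conjugate of $t'$, then after composing with an inner automorphism we have $u=1$.
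\end{proof}

\subsection{Small unknowns}

For the rest of the paper, fix computable tame complexes $K,K'$ for $G,G'$, and a matching. We may assume that it pairs Seifert vertices with Seifert vertices, as otherwise there is no solution.

For a Seifert vertex $v$, we call $\alpha_v$ and the $\gamma_a$ with $t(a)=v$ the \emph{unknowns at $v$}. All other unknowns are called \emph{small}. Each of the equations \eqref{e1}--\eqref{e3} is indexed by an arrow $a$, and we say that it is an equation \emph{at} $t(a)$. The unknowns at a Seifert vertex $v$ occur only in the equations at $v$.

We code the small unknowns by integers. A small stabiliser which is not cyclic has a normal form $w^is^j$, where $w$ generates its fibre and $s$ has least positive degree. A degree-preserving isomorphism between two such groups exists only if they are both abelian or both non-abelian, and $\deg s=\deg s'$. The isomorphisms are then given by
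\begin{equation}\label{smalliso}
w\mapsto w'^{\pm1},\qquad s\mapsto w'^ks'\qquad(k\in\Z),
\end{equation}
and we code them by the sign and by $k$. Between cyclic groups there are at most two isomorphisms.

We call a condition on the small unknowns \emph{definable} if we can compute a formula of Presburger arithmetic that expresses it. The truth of a Presburger sentence is decidable.

\begin{lemma}\label{smalleq}
The equations at simplices other than Seifert vertices are definable. So is membership in a given coset of a finitely generated subgroup of a finite product of small groups.
\end{lemma}
\begin{proof}
In the coordinates above, the following are given by linear formulas with cases according to parity and sign: multiplication, the degree, a fixed homomorphism applied to an unknown element, and an unknown isomorphism \eqref{smalliso} applied to a fixed element. It is enough to check \eqref{e1} on generators, and then \eqref{e1}--\eqref{e3} involve only these operations.

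A finite product of small groups has a free abelian subgroup of finite index. By Schreier's method, a coset of a finitely generated subgroup is a computable finite union of translates of a sublattice of it.
\end{proof}

\begin{lemma}\label{normalise}
For each edge $e\in\Sigma$ with a Seifert endpoint, one can compute a finite set $\Lambda_e$ of isomorphisms with the following property. If there is a solution of \eqref{e1}--\eqref{e3}, then there is one in which $\alpha_e\in\Lambda_e$ for all such $e$, and in which $\alpha_v$ and $n_v$ are unchanged for every vertex $v$.
\end{lemma}
\begin{proof}
If $G_e$ is cyclic there is nothing to prove. Otherwise $G_e$ is flat at its Seifert endpoint, so it contains the central generator $z=w^is^j$, where $j\neq0$. By \eqref{e1}, $\alpha_e$ sends $z$ to the corresponding central generator $z'$. If $G_e$ is abelian, this determines $k$ in \eqref{smalliso} once the sign is chosen.

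If $G_e$ is a Klein bottle group, then composing $\alpha_e$ with $\ad_{w'}$ changes $k$ by $2$. By Lemma \ref{develop} we can achieve this by replacing $k_e$ with $w'k_e$. This changes no other $\alpha_\sigma$, and no $n_\sigma$. So we may assume that $k\in\{0,1\}$.
\end{proof}

\subsection{Seifert vertices}

\begin{lemma}\label{local}
Let $v\in\Sigma$ be a Seifert vertex. Fix the isomorphism $\alpha_e$ for every edge $e\in\Sigma$ with an arrow to $v$. Then the following condition on the remaining small unknowns is definable: the equations at $v$ can be solved for the unknowns at $v$.
\end{lemma}
\begin{proof}
Put $Z=G_v$, $Z'=G'_{v'}$ and $\alpha=\alpha_v$. Let $I$ be the set of arrows that end at $v$. For $a\in I$, let $E_a\leq Z$ and $E'_a\leq Z'$ be the images of $\psi_a$ and $\psi_{a'}$. Let $\theta_a:E_a\to E'_a$ be the isomorphism induced by $\alpha_{i(a)}$. These groups are trivial when $i(a)$ is a triangle, so all the $\theta_a$ are now fixed.

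For each composable pair $(a,b)$ with $a\in I$, put $c_{a,b}=\psi_{a'}(\gamma_b)\in E'_a$. Let $d_a$ be the right hand side of \eqref{e3}. Both are definable functions of the small unknowns. Writing $g=g_{a,b}$ and $g'=g_{a',b'}$, the equations at $v$ are
\begin{align}
\alpha(x)&=\gamma_a\,\theta_a(x)\,\gamma_a^{-1}\quad\text{for generators $x$ of $E_a$},\label{l1}\\
\alpha(g)&=\gamma_a\,c_{a,b}\,g'\,\gamma_{ab}^{-1},\label{l2}\\
\deg\gamma_a&=d_a.\label{l3}
\end{align}

\noindent\emph{Passing to virtually free groups.} There is no solution unless the central generators of $Z$ and $Z'$ have the same degree $D$, so assume that they do. By Lemma \ref{seifert}(1), the degree-preserving isomorphisms $Z\to Z'$ correspond bijectively to the isomorphisms $\bar Z\to\bar Z'$ that preserve degree modulo $D$. Also, an equation holds in $Z'$ exactly when it holds in $\bar Z'$ and its two sides have equal degree.

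The two sides of \eqref{l1} always have equal degree. Given \eqref{l3}, equality of degrees in \eqref{l2} is a linear condition on the $d_a$ and $\deg c_{a,b}$. An element $\bar\gamma_a$ has a preimage of degree $d_a$ exactly when $\deg\bar\gamma_a\equiv d_a \bmod D$.

So consider \eqref{l1} and \eqref{l2} as equations in $\bar Z'$, and regard the $\bar c_{a,b}\in\bar E'_a$ as unknowns too. Let
$$\Omega\subseteq\prod_{(a,b)}\bar E'_a\times(\Z/D)^I$$
be the set of values of $\big((\bar c_{a,b}),(\deg\bar\gamma_a)\big)$ over all solutions. By Lemma \ref{smalleq}, it suffices to show that $\Omega$ is a computable finite union of cosets of finitely generated subgroups. From now on we work in $\bar Z$ and $\bar Z'$, and we drop the bars.

\medskip
\noindent\emph{Reducing to Whitehead systems.} By Definition \ref{tame}(4), each $E'_a$ is now finite or is the image of a flat subgroup. We may assume that $E_a$ is of the same kind, as otherwise \eqref{l1} has no solution.

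When $E'_a$ is finite, we split into finitely many cases by fixing the values of the $c_{a,b}$. Then \eqref{l2} has the form allowed in a Whitehead system.

When $E'_a$ is infinite, let $w$ generate the fibre of $E_a$, and put $w'=\theta_a(w)$. Then $E'_a$ is the normaliser of $\langle w'\rangle$. Given $\alpha$ and $\gamma$ satisfying \eqref{l1}, define $c$ by $\alpha(g)=\gamma_acg'\gamma_{ab}^{-1}$. Then
$$\alpha(g^{-1}wg)=\gamma_{ab}\,g'^{-1}(c^{-1}w'c)g'\,\gamma_{ab}^{-1}.$$
So \eqref{l2} holds for some $c_{a,b}\in E'_a$ exactly when
\begin{equation}\label{l4}
\alpha(g^{-1}wg)=\gamma_{ab}\,(g'^{-1}w'^{\pm1}g')\,\gamma_{ab}^{-1}
\end{equation}
for one choice of sign. We split into further cases by fixing these signs, and we replace \eqref{l2} with \eqref{l4}.

In each case we now have a Whitehead system, with $\pi$ and $\pi'$ the degree maps modulo $D$. By Lemma \ref{whitehead}, we can discard the cases with no solution. In every other case we can find one solution, and generators for the group $\mathcal A$ that acts transitively on the solutions.

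\medskip
\noindent\emph{Computing $\Omega$.} Let $(\beta,\delta)\in\mathcal A$ act on a solution by \eqref{law}. Since $\beta$ preserves degree modulo $D$, the residue $\deg\gamma_a$ increases by $\deg\delta_a$.

Now consider $c_{a,b}=\gamma_a^{-1}\alpha(g)\gamma_{ab}g'^{-1}$, where $E'_a$ is infinite. Because the system includes \eqref{l1}, $\beta$ agrees with $\ad_{\delta_a}$ on $E'_a$. So $c_{a,b}$ is replaced by
$$\delta_a^{-1}\,\beta(c_{a,b}\,g')\,\delta_{ab}\,g'^{-1}=c_{a,b}\,\kappa_{a,b},\qquad\text{where }\ \kappa_{a,b}=\delta_a^{-1}\beta(g')\delta_{ab}g'^{-1}.$$
The element $\kappa_{a,b}$ lies in $E'_a$, and it depends only on $(\beta,\delta)$. When $E'_a$ is finite, $c_{a,b}$ does not change, and we put $\kappa_{a,b}=1$.

Thus $\mathcal A$ acts on values by right multiplication by the tuples $\big((\kappa_{a,b}),(\deg\delta_a)\big)$. The values that occur in this case therefore form a single coset of the subgroup generated by the tuples coming from generators of $\mathcal A$. The set $\Omega$ is the union of these cosets over the finitely many cases.
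\end{proof}

\begin{proposition}\label{presburger}
Given computable tame complexes and a matching, one can decide whether \eqref{e1}--\eqref{e3} have a solution. One can also impose any definable condition on the $n_v$ and the small $\alpha_v$, where $v$ ranges over vertices.
\end{proposition}
\begin{proof}
By Lemma \ref{normalise}, it is enough to consider finitely many choices of the $\alpha_e$ for the edges with a Seifert endpoint. Fix one such choice. The unknowns at different Seifert vertices never occur in the same equation, so Lemma \ref{local} eliminates them one vertex at a time. Together with Lemma \ref{smalleq}, this expresses the existence of a solution as a computable sentence of Presburger arithmetic, which we can decide.
\end{proof}

\end{document}
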